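# On Irrevocable Matching with Arriving Servers, and a Tight Bound for the k-Taxi Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider minimum-weight bipartite matching in a metric space where both servers and clients arrive over time. Each client must be matched at once, and irrevocably, to a free server that is already present. The benchmark is the cheapest matching in which every client gets a server that arrived before it. The problem contains classical online metric matching, the $k$-server problem and the (hard) $k$-taxi problem.

We determine its randomized competitive ratio on $n$-point metric spaces. We give an $O(\log^2 n)$-competitive algorithm, which matches a known lower bound. The ratio is independent of the number of servers, the number of clients and the spread of the metric, and there is no additive term. In particular, the worst-case ratio of the $k$-taxi problem on $n$ points is $\Theta(\log^2 n)$. The algorithm draws a random price for every point, once, and then follows the offline optimum of the priced instance. In Euclidean spaces of fixed dimension, with locations unknown in advance, we obtain ratio $O(\log^2 m)$ for $m$ clients.

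## 1 Introduction

**Background.** How good can a matching be if it is built while the input arrives and may hardly be changed? De Berg, Schmidt-Kraepelin and Ștef [1] study this question on the line, measuring the *stability* of an algorithm by the number of edges it changes per update. One of their results is a strong impossibility. When server–client pairs are inserted, stability $o(\log n)$ forces an unbounded approximation ratio.

The optimum in that result may give a client a server that shows up much later. When clients must be served on arrival, as in ride hailing, no dispatcher can do this, even with full knowledge of the future. It is then natural to compare against the best *causal* matching, in which every server precedes its client, and to allow spare servers. We ask how well this benchmark can be approximated without ever removing an edge.

Three well-known problems are special cases. Below, $n$ is the number of points of the metric space and $\sigma$ is its spread.

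If all servers arrive first, we obtain *online metric matching*, introduced by Kalyanasundaram and Pruhs [2] and by Khuller, Mitchell and Vazirani [3]. For $k$ servers, Bansal, Buchbinder, Gupta and Naor [4] achieve ratio $O(\log^2 k)$.

If there are $k$ initial servers and each client is followed by a new server at the same point, we obtain the *$k$-server problem*. Bubeck, Cohen, Lee, Lee and Mądry [5] gave ratio $O(\log^2 k\log n)$, and a recent preprint [6] gives $O(\log^2(k+1))$. Bubeck, Coester and Rabani [7] proved a lower bound of $\Omega(\log^2 k)$ on suitable spaces with $k+1$ points.

If the new server may appear anywhere, we obtain the hard *$k$-taxi problem*. A taxi drives to a passenger and becomes free at the passenger's destination, and only the distance driven empty is charged. These free relocations make the problem much harder. Coester and Koutsoupias [8] showed that deterministic algorithms have ratio at least $2^k-1$, and gave a randomized algorithm with ratio $O(2^k\log n)$. Later bounds are $O((n\log k)^2\log n)$ by Bubeck, Buchbinder, Coester and Sellke [9], and $2^{O(\sqrt{\log k\log\sigma})}\log n$ by Buchbinder, Coester and Naor [10]. The work closest to ours is by Gupta, Kumar and Panigrahi [11], who achieve $O(\log^3\sigma\cdot\log^2(nk\sigma))$. We know of no earlier bound that is polylogarithmic in $n$ alone.

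**Our results.** In Section 2 we present an $O(\log^2 n)$-competitive algorithm for arbitrary arrivals of servers and clients in any $n$-point metric space. This gives the same ratio for the $k$-taxi problem, for every $k$, and the bound is optimal up to a constant factor. In Section 3 we drop the assumption that the possible locations are known. On the line, and in $\mathbb R^D$ for fixed $D$, we obtain ratio $O(\log^2 m)$, where $m$ is the number of clients.

Our algorithm is the Permutation algorithm of [2, 3], run with randomly perturbed costs. It uses neither a tree embedding nor a fractional relaxation. Several of its ingredients have a history.

- Following a perturbed optimum is the method of Kalai and Vempala [12]. For paging, Brodal, Moruz and Negoescu [13] use random priorities to choose among offline solutions.
- Charging movement to the growth of an optimal value, by integration by parts, is how the Steiner point is analyzed in convex body chasing; see Sellke [14].
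- Our prices are built from the top-ranked point in each ball. The telescoping of ball sizes that controls them is due to Fakcharoenphol, Rao and Talwar [15].
- Our removal of the spread resembles the special treatment of heavy subtrees in metrical task systems [16].

What is new is a random function with Lipschitz constant $O(\log n)$ whose distribution tolerates being raised around any given point, at all relevant scales.

**Notation and terminology.** Let $(X,d)$ be a known metric space with $n\ge2$ points. We write $B(x,\theta)$ for the closed ball of radius $\theta$ around $x$, and $\log$ for the binary logarithm. For $h:X\to\mathbb R$, let $\mathrm{Lip}(h):=\max_{x\ne y}(h(y)-h(x))/d(x,y)$.

The input is a finite sequence of servers and clients located at points of $X$, with repetitions allowed. Every prefix contains at least as many servers as clients. A function on $X$ is applied to a server or client through its location. The clients are $r_1,\dots,r_m$ in order of arrival.

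Let $\mathcal M_t$ be the set of matchings that assign each of $r_1,\dots,r_t$ to a distinct server that arrived before it. The *weight* of a matching is the total length of its edges, and $\mathrm{OPT}$ is the minimum weight in $\mathcal M_m$. A randomized algorithm is *$\alpha$-competitive* if, on every fixed input, the weight $\mathrm{ALG}$ of its matching satisfies $\mathbb E[\mathrm{ALG}]\le\alpha\cdot\mathrm{OPT}$.

We use the following standard fact.

**Observation 1.** *Let $c$ be arbitrary real edge costs, and let $M_{t-1}$ have minimum cost in $\mathcal M_{t-1}$. Then some minimum-cost matching in $\mathcal M_t$ is obtained from $M_{t-1}$ by augmenting along one path, from $r_t$ to a server $s_t$ that is unmatched in $M_{t-1}$. This server arrived before $r_t$.*

*Proof.* Let $M$ have minimum cost in $\mathcal M_t$. The component $P$ of $M\triangle M_{t-1}$ containing $r_t$ is a path that ends at a server $s_t$ unmatched in $M_{t-1}$. We have $M\triangle P\in\mathcal M_{t-1}$ and $M_{t-1}\triangle P\in\mathcal M_t$. Their costs sum to $c(M)+c(M_{t-1})$, so both are optimal. The server $s_t$ precedes its partner in $M$, and hence precedes $r_t$. ∎

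## 2 An $O(\log^2 n)$-competitive algorithm

The Permutation algorithm matches $r_t$ to the server $s_t$ of Observation 1. Its weakness is that $s_t$ can be far from $r_t$ although the optimal cost hardly increases. Random prices make this unlikely. We first define the prices, and then show that they distort the costs only mildly. After that we charge the length of each edge $r_ts_t$ to the increase of the optimal cost.

### 2.1 The prices

**Scales and cores.** Let $J$ be the set of integers $j$ such that some distance in $X$ lies in $(4\cdot2^j,\,8\cdot2^j]$. Note that $|J|\le n^2/2$. For $j\in J$, define the *core*
$$K_j:=\{x\in X:\ |B(x,16\cdot2^j)|<2\,|B(x,2^j)|\}.$$
The scales in $J(x):=\{j\in J: x\notin K_j\}$ are called *active* for $x$. Define
$$f_j(x):=\min\{d(x,K_j),\,2^j\}\qquad\text{and}\qquad f:=\sum_{j\in J}f_j,$$
where $d(x,\emptyset)=\infty$. Each $f_j$ is nonnegative and 1-Lipschitz, and $f_j(x)=0$ unless $j\in J(x)$.

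The next lemma bounds the length of an edge using only the few scales that are active for its client, plus a difference of values of $f$.

**Lemma 2.**

1. *For all $x\in X$ we have $|J(x)|\le4\log n$.*
2. *We have $\mathrm{Lip}(f)\le4\log n$.*
3. *For all $r,s\in X$,*
$$\frac{d(r,s)}8\ \le\ f(s)-f(r)+\sum_{j\in J(r)}\Big(2^j\,\mathbf 1[d(r,s)>4\cdot2^j]+f_j(r)-f_j(s)\Big).$$

*Proof.* The product of $|B(x,2^{j+4})|/|B(x,2^j)|$ over all integers $j$ telescopes to $n^4$. Every factor is at least 1, and the factors with $j\in J(x)$ are at least 2. This proves part 1. Part 2 follows because
$$f(y)-f(x)\le\sum_{j\in J(y)}\big(f_j(y)-f_j(x)\big)\le|J(y)|\,d(x,y).$$

Since $f_j(r)=0$ for $j\notin J(r)$, the right-hand side in part 3 equals
$$\sum_{j\in J(r)}2^j\,\mathbf 1[d(r,s)>4\cdot2^j]+\sum_{j\in J\setminus J(r)}f_j(s).$$
All these terms are nonnegative, so we may assume $r\ne s$. Choose $j\in J$ such that $L:=2^j$ satisfies $4L<d(r,s)\le8L$. It suffices to show that the term with index $j$ equals $L$. This is clear if $j\in J(r)$.

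Otherwise $r\in K_j$. Suppose that $f_j(s)<L$. Then some $y\in K_j$ has $d(s,y)<L$, and so $3L<d(r,y)<9L$. The balls $B(r,L)$ and $B(y,L)$ are disjoint, and both lie in $B(r,16L)\cap B(y,16L)$. Whichever of $r$ and $y$ has the smaller ball of radius $L$ therefore violates the definition of $K_j$, a contradiction. ∎

**The price function.** Draw independent exponential random variables of mean 1: a variable $\xi_{j,p}$ for each $j\in J$ and $p\in X$, and a variable $\eta_j$ for each $j\in J$. Let $\omega$ be the vector of all these variables. Define
$$\mu_j(x,\theta):=\max_{p\in B(x,\theta)}\xi_{j,p},\qquad g_j(x):=\int_{2^j}^{2^{j+1}}\mu_j(x,\theta)\,\mathrm d\theta .$$
The *price* of a point $x$ is
$$g(x):=\sum_{j\in J}\big(g_j(x)+\eta_jf_j(x)\big).$$

The point attaining the maximum in $\mu_j(x,\theta)$ is the *$j$-winner* of $B(x,\theta)$, with ties broken by a fixed order on $X$. Let $Q_j(x)$ be the set of $j$-winners of the balls $B(x,\theta)$ with $2^j\le\theta\le2^{j+1}$.

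**The algorithm.** Let $\lambda:=56\ln n$.

1. Before the first arrival, draw $\omega$ repeatedly until $\mathrm{Lip}(g)\le\lambda$. Define the *cost* of an edge between a client $r$ and a server $s$ as
$$c(r,s):=4\lambda\,d(r,s)+g(r)-g(s).$$
Set $M_0:=\emptyset$.
2. When $r_t$ arrives, compute a minimum-cost matching $M_t\in\mathcal M_t$ and a server $s_t$ as in Observation 1, using a fixed tie-breaking rule. Match $r_t$ to $s_t$.

The matchings $M_t$ are only used internally. The servers in $M_{t-1}$ are exactly $s_1,\dots,s_{t-1}$, so $s_t$ is present and free, and the output is feasible.

### 2.2 The prices are not too steep

From now on, expectations refer to a single, unconditioned draw of $\omega$. Besides the Lipschitz constant we need to control
$$R:=\max_{x\in X}\sum_{j\in J(x)}|Q_j(x)|.$$

**Lemma 3.** *We have $\mathbb E[\mathrm{Lip}(g)]\le28\ln n$ and $\mathbb E[R]\le6\log n$. In particular, $\Pr[\mathrm{Lip}(g)\le\lambda]\ge1/2$.*

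*Proof.* We repeatedly use the following consequence of Jensen's inequality, valid for $\beta>0$:
$$\mathbb E\big[\max_iZ_i\big]\le\frac1\beta\ln\sum_i\mathbb E\big[e^{\beta Z_i}\big].\tag{1}$$

Let $\xi_{\max}$ be the largest of all $\xi_{j,p}$. Define
$$Y_j(x):=\mu_j(x,4\cdot2^j)-\mu_j(x,2^j),\qquad Y(x):=\sum_{j\in J}Y_j(x),\qquad H(x):=\sum_{j\in J(x)}\eta_j .$$
Fix $x\ne y$, let $\delta:=d(x,y)$, and consider a scale $L=2^j$. If $L<\delta$, then $g_j(y)-g_j(x)\le L\,\xi_{\max}$, and these scales together contribute at most $2\delta\,\xi_{\max}$. If $L\ge\delta$, then $\mu_j(y,\theta)\le\mu_j(x,\theta+\delta)$ gives
$$g_j(y)-g_j(x)\le\int_{2L}^{2L+\delta}\mu_j(x,\theta)\,\mathrm d\theta-\int_{L}^{L+\delta}\mu_j(x,\theta)\,\mathrm d\theta\le\delta\,Y_j(x).$$
Finally, $\sum_j\eta_j(f_j(y)-f_j(x))\le\delta H(y)$. Hence
$$\mathrm{Lip}(g)\le2\xi_{\max}+\max_xY(x)+\max_xH(x).$$

We bound each of the three terms by (1) with $\beta=1/2$. An exponential variable $\xi$ of mean 1 has $\mathbb E[e^{\xi/2}]=2$. There are at most $n^3/2$ variables $\xi_{j,p}$, so $\mathbb E[\xi_{\max}]\le6\ln n$. By Lemma 2 we have $\mathbb E[e^{H(x)/2}]=2^{|J(x)|}\le n^4$, so $\mathbb E[\max_xH(x)]\le10\ln n$.

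For $Y_j(x)$, let $a:=|B(x,2^j)|$ and $b:=|B(x,4\cdot2^j)|$. By memorylessness, each of the $b-a$ outer variables exceeds $\mu_j(x,2^j)+u$ with probability $e^{-u}/(a+1)$, for $u\ge0$. A union bound gives
$$\mathbb E\big[e^{Y_j(x)/2}\big]=1+\int_0^\infty\tfrac12e^{u/2}\Pr[Y_j(x)>u]\,\mathrm du\le1+\frac{b-a}{a+1}\le\frac ba .$$
Different scales are independent and the ratios $b/a$ telescope, so $\mathbb E[e^{Y(x)/2}]\le n^2$. Thus $\mathbb E[\max_xY(x)]\le6\ln n$. Altogether $\mathbb E[\mathrm{Lip}(g)]\le(12+6+10)\ln n$, and the probability bound follows from Markov's inequality.

To bound $R$, list the points by increasing distance from $x$. Now let $a:=|B(x,2^j)|$ and $b:=|B(x,2^{j+1})|$. Then $|Q_j(x)|-1$ is at most the number of positions $i\in\{a+1,\dots,b\}$ at which the variables $\xi_{j,p}$ reach a new maximum along the list. These record events are independent, and the event at position $i$ has probability $1/i$. Therefore
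$$\mathbb E\big[2^{|Q_j(x)|-1}\big]\le\prod_{i=a+1}^b\Big(1+\frac1i\Big)=\frac{b+1}{a+1}\le\frac ba .$$
The product of these ratios over all scales is at most $n$. So (1) with $\beta=\ln2$ yields
$$\mathbb E\Big[\max_x\sum_{j\in J}(|Q_j(x)|-1)\Big]\le2\log n.$$
Adding $|J(x)|\le4\log n$ gives $\mathbb E[R]\le6\log n$. ∎

### 2.3 Charging an edge to the increase in cost

For the analysis we run Step 2 for every $\omega$, including those rejected in Step 1. Let $V_t:=\min_{M\in\mathcal M_t}c(M)$, and let $z_t:=V_t-V_{t-1}$ be the *increment* caused by $r_t$.

Let $G$ be the event that $\mathrm{Lip}(g)<2\lambda$. On $G$, every edge satisfies $2\lambda\,d(r,s)\le c(r,s)\le6\lambda\,d(r,s)$. In particular costs are nonnegative, and removing the edge of $r_t$ from $M_t$ shows that $V_{t-1}\le V_t$. Hence, on $G$,
$$z_t\ge0,\qquad\sum_{t=1}^mz_t=V_m\le6\lambda\,\mathrm{OPT},\qquad\mathrm{weight}(M_t)\le3\,\mathrm{OPT}.\tag{2}$$

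We replace the acceptance test by a continuous cutoff:
$$\chi:=\max\big\{0,\ \min\{1,\ 2-\mathrm{Lip}(g)/\lambda\}\big\}.$$
Thus $\chi=1$ when $\omega$ is accepted, and $\chi=0$ outside $G$.

The quantities $g(x)$, $V_t$ and $\chi$ are continuous, piecewise linear functions of $\omega$ with finitely many pieces. They are therefore Lipschitz in $\omega$, and differentiable almost everywhere. We write $\partial_v$ for the derivative in direction $v$. For a 0/1 vector $v$, let $|v|$ be its number of ones. An event $E$ is *$v$-closed* if $E+\tau v\subseteq E$ for all $\tau\ge0$.

The following lemma is the heart of the proof.

**Lemma 4.** *Let $v$ be a 0/1 vector and let $E$ be a $v$-closed event. Let $h:=\partial_vg$, and suppose that $\mathrm{Lip}(h)\le2|v|$ almost surely. Then, for every $t$,*
$$\mathbb E\big[\mathbf 1_E\,\chi\cdot(h(r_t)-h(s_t))\big]\le2|v|\cdot\mathbb E\big[\mathbf 1_E\mathbf 1_G\,z_t\big].$$

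*Proof.* We first show that, almost everywhere,
$$\partial_vz_t=h(r_t)-h(s_t).\tag{3}$$
Take a point $\omega_0$ with positive coordinates at which all the functions above are differentiable. Freeze the matchings $M_{t-1}$ and $M_t$ computed at $\omega_0$. As a function of $\omega$, the difference $c(M_t)-V_t$ is nonnegative and vanishes at $\omega_0$, so its derivative there is zero. The same holds for $t-1$. The vertex sets of the two matchings differ exactly in $r_t$ and $s_t$, so
$$c(M_t)-c(M_{t-1})=4\lambda\big(\mathrm{weight}(M_t)-\mathrm{weight}(M_{t-1})\big)+g(r_t)-g(s_t).$$
The first term on the right is constant in $\omega$, and (3) follows.

Next, let $F:=\chi z_t$. By (2), truncating $z_t$ to the interval $[0,6\lambda\,\mathrm{OPT}]$ does not change $F$. So $F$ is nonnegative, bounded and Lipschitz. The density of $\omega$ is $\exp(-\sum_i\omega_i)$ on the nonnegative orthant. For $\tau>0$, a change of variables therefore gives
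$$\mathbb E\big[\mathbf 1_E(\omega)F(\omega+\tau v)\big]=e^{\tau|v|}\,\mathbb E\big[\mathbf 1_{E+\tau v}F\big]\le e^{\tau|v|}\,\mathbb E\big[\mathbf 1_EF\big].$$
Subtract $\mathbb E[\mathbf 1_EF]$, divide by $\tau$, and let $\tau\to0$. By dominated convergence,
$$\mathbb E\big[\mathbf 1_E\,\partial_vF\big]\le|v|\cdot\mathbb E\big[\mathbf 1_EF\big]\le|v|\cdot\mathbb E\big[\mathbf 1_E\mathbf 1_G\,z_t\big].\tag{4}$$

Since $\mathrm{Lip}$ is a seminorm, we have $|\partial_v\chi|\le\mathrm{Lip}(h)/\lambda\le|v|$ almost everywhere. Outside $G$ the function $\chi$ is at its minimum, so there its derivative vanishes almost everywhere. Hence
$$\chi\,\partial_vz_t=\partial_vF-z_t\,\partial_v\chi\le\partial_vF+|v|\,\mathbf 1_G\,z_t .$$
Together with (3) and (4), this proves the lemma. ∎

We apply Lemma 4 to the two kinds of terms in the sum in Lemma 2.

**Lemma 5.** *For every $t$ and every $j\in J$,*

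1. $\mathbb E\big[\chi\cdot2^j\,\mathbf 1[d(r_t,s_t)>4\cdot2^j]\big]\le2\,\mathbb E\big[\mathbf 1_G\,|Q_j(r_t)|\,z_t\big]$, *and*
2. $\mathbb E\big[\chi\cdot(f_j(r_t)-f_j(s_t))\big]\le2\,\mathbb E\big[\mathbf 1_G\,z_t\big]$.

*Proof.* For part 2, let $v$ be the unit vector of the coordinate $\eta_j$, and let $E$ be the whole probability space. Then $h=f_j$ is 1-Lipschitz, and Lemma 4 applies.

For part 1, let $L:=2^j$ and fix a nonempty set $Q\subseteq B(r_t,2L)$. Let $E$ be the event that $Q_j(r_t)=Q$, and let $v$ indicate the coordinates $\xi_{j,p}$ with $p\in Q$. Raising the variables of all these winners by the same amount does not change the winner of any ball $B(r_t,\theta)$ with $\theta\in[L,2L]$. So $E$ is $v$-closed.

Almost surely the variables are distinct. Then $h(y)=\partial_vg(y)$ is the measure of the set of $\theta\in[L,2L]$ for which the $j$-winner of $B(y,\theta)$ belongs to $Q$. For $p\in Q$, let $A_p$ be the set of points whose variable at scale $j$ exceeds $\xi_{j,p}$. The point $p$ wins $B(y,\theta)$ exactly when
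$$d(y,p)\le\theta<d(y,A_p).$$
After truncation to $[L,2L]$, both ends of this interval are 1-Lipschitz in $y$. Summing over $p\in Q$ gives $\mathrm{Lip}(h)\le2|Q|$.

On $E$ we have $h(r_t)=L$, which is the largest value $h$ can take. If $d(r_t,y)>4L$, then $B(y,2L)$ is disjoint from $Q$, so $h(y)=0$. Hence, on $E$,
$$h(r_t)-h(s_t)\ge L\cdot\mathbf 1[d(r_t,s_t)>4L].$$
Applying Lemma 4 and summing over all choices of $Q$ proves part 1. ∎

**Summing over the clients.** The servers $s_1,\dots,s_m$ are exactly the servers of $M_m$. So on $G$, by Lemma 2 and (2),
$$\sum_{t=1}^m\big(f(s_t)-f(r_t)\big)=\sum_{(r,s)\in M_m}\big(f(s)-f(r)\big)\le12\log n\cdot\mathrm{OPT}.$$
Apply part 3 of Lemma 2 to every edge $r_ts_t$, multiply by $\chi$, and take expectations. The sets $J(r_t)$ are not random, because the input is fixed. Lemma 5, (2) and Lemma 3 now give
$$
\begin{aligned}
\tfrac18\,\mathbb E[\chi\cdot\mathrm{ALG}]
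&\le12\log n\cdot\mathrm{OPT}+2\,\mathbb E\Big[\mathbf 1_G\sum_{t=1}^mz_t\sum_{j\in J(r_t)}\big(|Q_j(r_t)|+1\big)\Big]\\
&\le12\log n\cdot\mathrm{OPT}+4\,\mathbb E\Big[\mathbf 1_G\,R\sum_{t=1}^mz_t\Big]\\
&\le(12+144\lambda)\log n\cdot\mathrm{OPT}.
\end{aligned}
$$
The actual algorithm conditions on $\mathrm{Lip}(g)\le\lambda$. This event has probability at least $1/2$, and $\chi=1$ on it. The expected weight of the output is therefore at most $2\,\mathbb E[\chi\cdot\mathrm{ALG}]=O(\log^2n)\cdot\mathrm{OPT}$.

Step 1 takes at most two draws in expectation, and each draw needs polynomially many arithmetic operations. We have proved our main result.

**Theorem 6.** *On every $n$-point metric space there is a randomized $O(\log^2n)$-competitive algorithm for online matching with arriving servers. It makes all its random choices before the first arrival, in expected polynomial time, and then computes one cheapest augmenting path per client.*

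**Corollary 7.** *For every $k$ and every $n$-point metric space, there is a randomized $O(\log^2n)$-competitive algorithm for the hard $k$-taxi problem, with no additive term.*

*Proof.* Start with one server at the position of each taxi. Represent a ride from $a$ to $b$ by a client at $a$ followed by a server at $b$. Between rides, the free servers are then the positions of the taxis, and the weight of the online matching is the distance driven empty.

Conversely, take any offline taxi schedule. Match each passenger to the server created by the previous ride of the same taxi, or to that taxi's initial server if there was no previous ride. This matching is causal. By the triangle inequality, its weight is at most the distance that the schedule drives empty. ∎

### 2.4 A matching lower bound

Bubeck, Coester and Rabani [7] proved that there are metric spaces with $k+1$ points on which every randomized $k$-server algorithm has competitive ratio $\Omega(\log^2k)$. The $k$-server problem is the $k$-taxi problem in which every ride ends where it starts. Taking $k=n-1$, and using the reduction in Corollary 7, we see that both upper bounds are tight.

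**Theorem 8.** *The optimal randomized competitive ratio for online matching with arriving servers, in the worst case over $n$-point metric spaces, is $\Theta(\log^2n)$. The same holds for the hard $k$-taxi problem, in the worst case over $k$ and over $n$-point metric spaces.*

## 3 Locations that are not known in advance

In the geometric setting of [1], points may appear anywhere on the line. We now allow servers and clients at arbitrary points of $\mathbb R^D$, where $D$ is fixed. We first assume that upper bounds on the optimum and on the number of clients are given.

**Lemma 9.** *For all $W>0$ and $N\ge2$ there is an online algorithm $\mathcal A(W,N)$ in $\mathbb R^D$ whose matching has expected weight $O(W\log^2N)$ on every input with $\mathrm{OPT}\le W$ and at most $N$ clients.*

*Proof.* Round each location to the nearest point of the grid $\gamma\mathbb Z^D$, where $\gamma:=W/N$. This changes the weight of any matching by at most $\sqrt D\,W$. It thus suffices to handle the rounded input, whose optimum is at most $W':=(1+\sqrt D)W$.

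Let $q:=\lceil12W'/\gamma\rceil$, and let $X:=\gamma\mathbb Z^D/q\gamma\mathbb Z^D$ be the discrete torus, with quotient metric $d'$. It has $q^D=N^{O(1)}$ points. For grid points we have $d'\le d$, with equality whenever $d\le6W'$.

Construct the price function $g$ on $(X,d')$, and give each grid point the price of its image in $X$. Run the algorithm of Section 2 with costs $4\lambda\,d(r,s)+g(r)-g(s)$, where $d$ is the Euclidean distance.

Since $d'\le d$, the bounds in (2) remain valid, and $f$ is still $(4\log|X|)$-Lipschitz with respect to $d$. Lemmas 2–5 hold with $d'$ as the metric on $X$. The summation preceding Theorem 6 therefore gives
$$\mathbb E\Big[\sum_td'(r_t,s_t)\Big]=O(W'\log^2N).$$
Finally, $r_t$ and $s_t$ are joined by a path in $M_{t-1}\cup M_t$, so $d(r_t,s_t)\le6W'$ by (2). Hence $d(r_t,s_t)=d'(r_t,s_t)$ for all $t$. ∎

**Theorem 10.** *For fixed $D$, there is a randomized $O(\log^2m)$-competitive algorithm for online matching with arriving servers in $\mathbb R^D$, where $m\ge2$ is the number of clients. It needs no advance knowledge of $m$ or of the locations.*

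*Proof.* The optimum of the input seen so far never decreases. As long as it is zero, we can match each client to a free server at its own location.

Afterwards, when $r_t$ arrives, let $W_t$ be the current optimum rounded up to a power of 2. Let $N_t$ be the least number of the form $2^{2^i}$, with $i\ge0$, that is at least $t$. A *phase* is a maximal run of clients with the same pair $(W_t,N_t)$. The phases depend only on the input. In each phase we simulate a fresh copy of $\mathcal A(W_t,N_t)$ from the beginning of the input. In the initial zero-cost period, the real algorithm serves as its own simulation.

We maintain a bijection $\pi$ from the servers that are free in the simulation to those that are really free. A new server is mapped to itself. Let $\Phi:=\sum_sd(s,\pi(s))$, which is initially zero. When the simulation matches $r$ to $s$, we match $r$ to $\pi(s)$. We pay at most $d(r,s)+d(s,\pi(s))$, and $\Phi$ drops by $d(s,\pi(s))$.

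At the start of a phase, the old and the new simulation have matched the same clients. The paths in the symmetric difference of their matchings pair the servers free only in one with the servers free only in the other. We compose $\pi$ with this pairing. By the triangle inequality, $\Phi$ increases by at most the total weight of the two matchings.

The real weight is therefore at most twice the sum, over all phases, of the weight of the simulated matching at the end of the phase. By Lemma 9, its expectation is $O(\sum W\log^2N)$, where the sum runs over the distinct pairs $(W,N)$ that occur. Both $W$ and $\log N$ are powers of 2, with $W<2\,\mathrm{OPT}$ and $N\le m^2$. The sum is thus $O(\log^2m)\cdot\mathrm{OPT}$. ∎

## 4 Concluding remarks

Against the causal optimum, matching with arriving servers needs no recourse to achieve ratio $O(\log^2n)$, and no algorithm without recourse does asymptotically better on all $n$-point spaces. This settles the dependence on $n$ for the $k$-taxi problem.

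The lower bound uses servers that arrive over time. When all servers are present from the start, our analysis does not improve on [4], and we do not settle whether ratio $O(\log n)$ is possible in that case. Nor do we claim that Theorem 10 is tight on the line. It would also be interesting to know whether ratio $O(\log^2m)$ can be achieved in an arbitrary metric space that is revealed online. For our method, this would require prices that can be extended to new points without changing the old ones.
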